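# Finite F-representation type forces uniruledness, and fails for all K3 and smooth cubic surfaces

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove that a positive-dimensional projective variety with a homogeneous coordinate ring of finite F-representation type (FFRT) is uniruled. No assumption is made on the singularities, the polarization or the characteristic $p>0$. The proof rests on a sharp bound for the degrees of differential operators on non-uniruled varieties. We also prove that FFRT fails for every K3 surface, every smooth non-Fano complete intersection, and every smooth del Pezzo surface of degree at most four. This settles the cases of the Fermat quartic and the Fermat cubic left open by Mallory.

## 1. Introduction

Let $k$ be an algebraically closed field of characteristic $p>0$. We write $F$ for the absolute Frobenius and $q=p^e$. Varieties are integral, and unirulings need not be separable. A *graded domain* is an $\mathbb N$-graded domain finitely generated over $R_0=k$.

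A ring $R$ has *FFRT* if all the modules $F^e_*R$ are direct sums of copies of finitely many finitely generated modules [SVdB]. We say that a coherent sheaf $E$ on a projective variety $X$ has *finite Frobenius type* if only finitely many indecomposable sheaves occur as summands of the $F^e_*E$. If $\mathcal O_X$ has this property, $X$ is said to have *global FFRT* (GFFRT).

### Previous results

Mallory [M1, Theorems 6.6, 6.7 and 7.1] proved that FFRT fails for the section rings of:

* smooth non-uniruled Calabi–Yau $n$-folds with $H^i(\mathcal O_X)=0$ for $0<i<n$ and $p\ge (n-1)(n-2)$;
* non-unirational K3 surfaces;
* smooth non-Fano complete intersections with $\operatorname{Pic}X=\mathbb Z\cdot\mathcal O_X(1)$.

To my knowledge these are the strongest general results so far. Failure was also known for curves of positive genus, abelian varieties [ST], certain two-dimensional graded rings [HO], and a ten-point blow-up of $\mathbb P^2$ [Ha].

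Del Pezzo surfaces of degree at least 5 have GFFRT. They are toric in degree at least 6, and degree 5 is due to Hara [Ha]; see [M2] for the coordinate ring. In degree at most 4, $F^e_*\mathcal O_X$ is known not to be tilting [M3], but FFRT was open [M1, Example 1.2].

### New results

**Theorem A.** *Let $Z$ be one of the following:*

1. *a non-uniruled projective variety of positive dimension, with arbitrary singularities;*
2. *a K3 surface;*
3. *a smooth non-Fano complete intersection of positive dimension in projective space;*
4. *a smooth del Pezzo surface of degree 4.*

*Then no nonzero torsion-free coherent sheaf on $Z$ has finite Frobenius type. If a projective variety $X$ admits a surjective morphism to $Z$, then $X$ does not have GFFRT, and no graded domain $R$ with $\operatorname{Proj}R\cong X$ has FFRT.*

Parts (1)–(3) strengthen Mallory's three results in turn, and part (4) goes beyond the non-Fano setting. The conclusion for rings also applies over a perfect field, since FFRT is preserved by extension to the algebraic closure.

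A del Pezzo surface of degree at most 3 is a blow-up of one of degree 4. The Fano complete intersection surfaces are planes, quadrics, cubics and intersections of two quadrics. The first two have toric coordinate rings, which have FFRT [SVdB]. We therefore get two classifications.

**Corollary.** *A smooth del Pezzo surface has GFFRT if and only if its degree is at least 5. The coordinate ring of a smooth complete intersection surface has FFRT if and only if the surface has degree at most 2.*

In particular, $k[x,y,z,w]/(x^d+y^d+z^d+w^d)$ does not have FFRT when $d\geq 3$ and $p\nmid d$. This answers the questions about the Fermat cubic and quartic in [M1, Example 1.2 and Question 8.6].

Mallory's method is to show that there are no differential operators of negative degree. Such operators can exist on non-uniruled varieties (§7). We prove instead that their degrees are bounded.

**Theorem B.** *Let $X$ be a normal, projective, non-uniruled variety of dimension $n\ge1$. Compute degrees and slopes with respect to an ample divisor $H$, and put $\kappa=K_X\cdot H^{n-1}$. For every line bundle $A$ and every $e\geq 1$,*
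$$
\frac{\deg A}{q}+\frac{\kappa}{2}-\frac{\kappa}{q}\ \le\ \mu_{\min}(F^e_*A)\ \le\ \mu_{\max}(F^e_*A)\ \le\ \frac{\deg A}{q}+\frac{\kappa}{2}.
$$
*Consequently, a nonzero differential operator $A\to B$ between line bundles, of any order, satisfies*
$$
\deg A-\deg B\le K_X\cdot H^{n-1}.
$$

The last bound is sharp. It implies that homogeneous differential operators on $\bigoplus_m H^0(X,mH)$ have degree at least $-\kappa/H^n$, so this ring is never $D$-simple. Earlier bounds on the instability of Frobenius direct images [Su, LY] involve the instability of $\Omega_X$ or of associated bundles. Theorem B does not.

### Methods and credit

The link between FFRT and differential operators comes from [SVdB, TT, M1]. Section 3 uses Harder–Narasimhan foliations in the manner of Miyaoka, Ekedahl and Langer [Ek, L2]. It also uses a descent argument in the spirit of [RR]; a closely related argument appears in [JLR, §3]. Section 4 iterates the canonical filtration used by Sun [Su].

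The main new construction is a tower of inseparable covers whose relative cotangent bundles are positive and whose absolute cotangent slopes tend to zero. Part (4) has an independent proof, by a degree estimate for a correspondence induced by Frobenius on a family of rank two bundles.

## 2. Slopes on inseparable covers

In §§2–4, fix a normal projective variety $X$ of dimension $n\geq1$ and an ample divisor $H$. A *cover* $\pi:Y\to X$ is the normalization of $X$ in a finite purely inseparable extension of $k(X)$.

All covers have the same topological space, and we freely delete closed subsets of codimension at least two. Thus we may assume that the varieties are smooth, the maps are flat, torsion-free sheaves are bundles, and saturated subsheaves are subbundles. For a bundle $E$ on $Y$, set
$$
\deg E=\frac{c_1(E)\cdot(\pi^*H)^{n-1}}{\deg \pi},\qquad \mu(E)=\frac{\deg E}{\operatorname{rk}E},\qquad \kappa(Y)=\deg\Omega_Y .
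$$
Degrees are unchanged by pullback to a further cover, and $F^*$ multiplies them by $p$. The cover $Y^{1/q}$ is isomorphic to $Y$ as a scheme. Transporting a bundle from $Y$ to $Y^{1/q}$ along this isomorphism divides its degree by $q$.

We use three known facts.

**(F1) Strong slopes** ([RR, Theorem 3.23], [L1, Theorems 2.7 and 6.1]). A bundle is *strongly semistable* if it is semistable on every further cover. Tensor products of such bundles are strongly semistable. On some cover, the Harder–Narasimhan filtration of any given bundle $E$ has strongly semistable quotients.

These theorems are stated in [L1] for smooth varieties with nef polarizations. The normal case follows by passing to a smooth generically étale alteration [dJ], because separable pullback preserves Harder–Narasimhan filtrations.

We call the resulting filtration the *strong filtration*, and its slopes $b_1>\dots>b_s$ the *strong slopes*. Put $L_{\max}(E)=b_1$ and $L_{\min}(E)=b_s$. Let $\deg^+E$ be the sum of the degrees of the quotients of positive slope.

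Both $L_{\max}$ and $L_{\min}$ are additive on tensor products, and $\deg^+$ is additive on direct sums. A map $E\to E'$ vanishes if $L_{\min}(E)>L_{\max}(E')$. If it is generically surjective, then $L_{\min}(E')\geq L_{\min}(E)$.

**(F2) Bend and break** ([MM], [Ko, II.5.8]). A normal projective variety whose canonical divisor has negative degree with respect to an ample divisor is uniruled. So if $X$ is not uniruled, then $\kappa(Y)\ge0$ for every cover $Y$.

**(F3) Covers of height one** ([Ek]). Call a map of covers $\rho:Y'\to Y$ a *step* if $k(Y')^p\subset k(Y)\subsetneq k(Y')$. Locally,
$$
\mathcal O_{Y'}=\mathcal O_Y[t_1,\dots,t_r]/(t_i^p-f_i),
$$
where the $df_i$ are part of a basis of $\Omega_Y$. There is an exact sequence
$$
0\to F^*\Omega_{Y'/Y}\to\rho^*\Omega_Y\to\Omega_{Y'}\to\Omega_{Y'/Y}\to0, \tag{2.1}
$$
whose first map sends $F^*dt_i$ to $df_i$. Hence
$$
\kappa(Y)-\kappa(Y')=(p-1)\deg\Omega_{Y'/Y}. \tag{2.2}
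$$

## 3. A tower of positive steps

**Lemma 3.1.** *Let $E$ be a bundle on $Y$ with strong slopes $b_1>\dots>b_s$. Let $S$ be the $i$-th term of its strong filtration, where $i<s$. If $S$ is not defined on $Y$, there is a step $Y'\to Y$ with*
$$
L_{\min}(\Omega_{Y'/Y})\ge b_i-b_{i+1}.
$$

*Proof.* In a suitable basis of $E$ over $k(Y)$, the generic fibre of $S$ is the graph of a matrix $(s_{ab})$. Let $h\ge1$ be minimal such that all $s_{ab}^{p^h}$ lie in $k(Y)$. Put $u_{ab}=s_{ab}^{p^{h-1}}$, and let $\rho:Y'\to Y$ be the step obtained by adjoining the $u_{ab}$.

Let $E'=(F^{h-1})^*E$. Then $(F^{h-1})^*S$ descends to a subbundle $S'\subset\rho^*E'$, which is generically the graph of $(u_{ab})$. Let $Q'$ be the quotient. The canonical relative connection on $\rho^*E'$ has a second fundamental form
$$
S'\otimes Q'^\vee\to\Omega_{Y'/Y}.
$$
Its entries are the $du_{ab}$, so it is generically surjective. Its source has $L_{\min}=p^{h-1}(b_i-b_{i+1})$. ∎

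**Proposition 3.2.** *If $L_{\max}(\Omega_Y)>0$, there is a step $Y'\to Y$ with*
$$
L_{\min}(\Omega_{Y'/Y})\ge p^{-n}L_{\max}(\Omega_Y).
$$

*Proof.* Let $b_1>\dots>b_s$ be the strong slopes of $\Omega_Y$. Let $i$ be the least index such that $i=s$ or $b_i>pb_{i+1}$. Then $b_i\ge b_1/p^{n-1}>0$. It suffices to find a step with $L_{\min}(\Omega_{Y'/Y})\geq b_i/p$.

If $i=s$, take $Y'=Y^{1/p}$. Otherwise, let $S$ be the $i$-th term of the strong filtration. If $S$ is not defined on $Y$, apply Lemma 3.1 and note that $b_i-b_{i+1}>(1-1/p)b_i\ge b_i/p$.

Suppose that $S\subset\Omega_Y$ is defined on $Y$, and let $\mathcal G=S^\perp\subset T_Y$. Then
$$
L_{\min}(\mathcal G)=-b_{i+1},\qquad L_{\max}(T_Y/\mathcal G)=-b_i .
$$
The Lie bracket and the $p$-th power give $\mathcal O_Y$-linear maps from $\mathcal G\otimes\mathcal G$ and $F^*\mathcal G$ to $T_Y/\mathcal G$. Both vanish, since $b_i>2b_{i+1}$ and $b_i>pb_{i+1}$.

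By Jacobson's correspondence, the generic fibre of $S$ therefore has a basis $df_1,\dots,df_r$. Let $\rho:Y'\to Y$ be obtained by adjoining the $f_j^{1/p}$. By (2.1), the subbundles $F^*\Omega_{Y'/Y}$ and $\rho^*S$ of $\rho^*\Omega_Y$ agree generically, so they are equal. Thus $L_{\min}(\Omega_{Y'/Y})=b_i/p$. ∎

**Corollary 3.3.** *Suppose that $X$ is not uniruled, and let $\varepsilon>0$. There is a tower of steps $Y_m\to\dots\to Y_0=X$, with $m\geq0$, such that*
$$
(p-1)\sum_{i=1}^m\deg^+\Omega_{Y_i/Y_{i-1}}\le\kappa(X)
\qquad\text{and}\qquad \deg^+\Omega_{Y_m}<\varepsilon .
$$

*Proof.* Apply Proposition 3.2 repeatedly, as long as $L_{\max}(\Omega_{Y_i})\ge\varepsilon/n$. By (2.2), each step lowers $\kappa$ by at least $p^{-n}\varepsilon/n$. By (F2) the process stops, and then $\deg^+\Omega_{Y_m}<\varepsilon$.

Each relative cotangent bundle has $\deg^+=\deg$. So the left side of the first inequality equals $\kappa(X)-\kappa(Y_m)\le\kappa(X)$. ∎

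## 4. Proof of Theorem B

For a bundle $W$, let $T(W)=\operatorname{Sym}(W)/(w^p:w\in W)$. Local sections of $W^\vee$ act on $T(W)$ as derivations, which we call *contractions*. We have $T(W\oplus W')=T(W)\otimes T(W')$.

**Proposition 4.1.** *Let $\pi:Y_m\to\dots\to Y_0=X$ be a tower of steps, and put $W_i=\Omega_{Y_i/Y_{i-1}}$. For every line bundle $A$ on $Y_m$,*
$$
\mu_{\max}(\pi_*A)\le\deg A+\frac{p-1}{2}\sum_{i=1}^m\deg^+W_i .
$$

*Proof.* **One step.** Let $\rho:Y'\to Y$ be a step, $G$ a bundle on $Y'$, and $V\subset\rho_*G$ a subsheaf. Filter $\rho^*\rho_*G=\mathcal O_{Y'}\otimes_{\mathcal O_Y}G$ by powers of the ideal of the diagonal. This ideal is locally generated by the elements $t_j\otimes1-1\otimes t_j$. By (F3), the associated graded sheaf is $T(\Omega_{Y'/Y})\otimes G$.

The subsheaf $\operatorname{gr}(\rho^*V)$ has the same rank and degree as $V$. It also has two invariance properties.

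* It is stable under contractions. Indeed, for an $\mathcal O_Y$-derivation $\partial$ of $\mathcal O_{Y'}$, the operator $\partial\otimes1$ preserves $\rho^*V$, lowers the filtration by one, and induces contraction by $\partial$.
* It is stable under $1\otimes\phi$ whenever $\phi$ is a local $\mathcal O_{Y'}$-linear endomorphism of $G$ preserving $V$.

**Iteration.** Let $0\ne V\subset\pi_*A$, and let $A_i$ be the direct image of $A$ on $Y_i$. We suppress pullbacks of the $W_j$. Using the projection formula, the construction above gives successive subsheaves
$$
V_i\subset T(W_1\oplus\dots\oplus W_i)\otimes A_i
$$
with the rank and degree of $V$. Each $V_i$ is stable under all contractions: the first property handles $W_i^\vee$, and the second handles $W_j^\vee$ for $j<i$.

We end with a contraction-stable subsheaf $U\subset T(W)\otimes A$, where $W=\bigoplus W_i$ and $\mu(U)=\mu(V)$.

**The estimate.** Pass to a cover on which the strong filtration of $W$ is defined. Let $G_1,\dots,G_s$ be its quotients, with $G_1$ the subbundle. Choose a basis $w_1,\dots,w_r$ of the generic fibre adapted to this filtration. Let $c_j$ be the slope of the quotient to which $w_j$ belongs.

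A monomial $w^a$, with $0\le a_j<p$, has a multidegree $(\ell_1,\dots,\ell_s)$ with respect to these quotients. Order monomials by comparing $(\ell_s,\dots,\ell_1)$ lexicographically, and break ties lexicographically in $a$.

The multidegrees define a filtration of $T(W)$ by subbundles, with quotients $\bigotimes_i T^{\ell_i}(G_i)$. Such a bundle is a quotient of the semistable bundle $\bigotimes_i G_i^{\otimes\ell_i}$ and has the same slope. Hence it is semistable.

Let $\Sigma$ be the set of leading exponents of nonzero elements of the generic fibre of $U$. Then $|\Sigma|=\operatorname{rk}U$. The rank of each graded piece of $U$ is the number of elements of $\Sigma$ of that multidegree. Therefore
$$
\deg U\le\sum_{a\in\Sigma}\Big(\deg A+\sum_j a_jc_j\Big).
$$
If $a\in\Sigma$ and $a_j>0$, then $a_j\ne0$ in $k$. Applying $\partial/\partial w_j$ shows that lowering $a_j$ by one gives another element of $\Sigma$. So the average of $a_j$ over $\Sigma$ lies in $[0,(p-1)/2]$. It follows that $\mu(U)\le\deg A+\frac{p-1}2\deg^+W$. ∎

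*Proof of Theorem B.* Take the tower of Corollary 3.3, and extend it by the steps
$$
Y_m^{1/q}\to\dots\to Y_m^{1/p}\to Y_m .
$$
The relative cotangent bundles of the added steps have $\deg^+$ equal to $p^{-j}\deg^+\Omega_{Y_m}$, for $1\le j\le e$.

Transport $A$ to $X^{1/q}$ and pull it back to $Y_m^{1/q}$. The resulting line bundle has degree $\deg A/q$, and its direct image on $X$ contains $F^e_*A$. Proposition 4.1 gives
$$
\mu_{\max}(F^e_*A)\le\frac{\deg A}{q}+\frac\kappa2+\frac\varepsilon2 .
$$
Letting $\varepsilon\to0$ proves the upper bound. The argument applies to any line bundle on the smooth locus of $X$. So the lower bound follows from the duality
$$
(F^e_*A)^\vee\cong F^e_*(A^{-1}\otimes\omega_X^{1-q}).
$$

A nonzero differential operator $A\to B$ is $\mathcal O_X^q$-linear for large $q$. It thus gives a nonzero map $F^e_*A\to F^e_*B$, so $\mu_{\min}(F^e_*A)\le\mu_{\max}(F^e_*B)$. The two bounds now give $\deg A-\deg B\le\kappa$. ∎

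## 5. Proof of Theorem A, parts (1)–(3)

### Two reductions

The last sentence of Theorem A follows from its first assertion and the next lemma.

**Lemma 5.1.** *If a graded domain $R$ has FFRT, then $X=\operatorname{Proj}R$ has GFFRT. If $X$ has GFFRT and $f:X\to Z$ is surjective, then the nonzero torsion-free sheaf $f_*\mathcal O_X$ has finite Frobenius type.*

*Proof.* By [M1, Lemma 2.2], the modules $R^{1/q}$ are sums of shifts $M_j(\beta)$ of finitely many finitely generated $\mathbb Q$-graded modules.

Let $d$ be the sum of the degrees of a set of homogeneous algebra generators of $R$. Each $R^{1/q}$ is generated in degrees in $[0,d]$, so the shifts that occur are bounded. Also, the sheaf associated with $M_j(\beta)$ vanishes unless $\beta$ lies in one of finitely many cosets of $\mathbb Z$. Since $R^{1/q}$ sheafifies to $F^e_*\mathcal O_X$, the first claim follows from the Krull–Schmidt theorem.

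The second claim follows from $f_*F^e_*=F^e_*f_*$. ∎

**Lemma 5.2.** *Let $Z$ be a projective variety of dimension $n\geq1$, with a very ample divisor $H$ and normalization $\nu:\widetilde Z\to Z$. Suppose that a nonzero torsion-free sheaf $E$ on $Z$ has finite Frobenius type. Then there are nonzero differential operators $\mathcal O_{\widetilde Z}(aH)\to\mathcal O_{\widetilde Z}(bH)$ with $a-b$ arbitrarily large.*

*Proof.* By counting ranks, there are $\delta>0$ and an indecomposable sheaf $M$ that occurs at least $\delta q^n$ times in $F^e_*E$ for infinitely many $e$. For these $e$ we have $\dim\operatorname{Hom}(M,F^e_*E)\ge\delta q^n$.

Fix $j\geq1$. A nonzero section of $\mathcal O(jH)$ gives an exact sequence
$$
0\to E(-jH)\to E\to Q\to0
$$
with $\dim\operatorname{Supp}Q<n$. Choose a surjection $\mathcal O(-lH)^{\oplus N}\to M$. Then
$$
\dim\operatorname{Hom}(M,F^e_*Q)\le N\,h^0(Q(qlH))=O(q^{n-1}).
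$$
So for suitable $e$ there is a nonzero map $M\to F^e_*(E(-jH))$. Composing with a projection onto $M$ gives a nonzero map $F^e_*E\to F^e_*(E(-jH))$.

Choose $c$, independent of $j$, and generic isomorphisms
$$
\nu_*\mathcal O_{\widetilde Z}(-cH)^{\oplus r}\to E\to\nu_*\mathcal O_{\widetilde Z}(cH)^{\oplus r}.
$$
Composing and taking a nonzero matrix entry gives an $\mathcal O_Z$-linear map
$$
F^e_*\big(\mathcal O_{\widetilde Z}(-cH)\big)\to F^e_*\big(\mathcal O_{\widetilde Z}((c-j)H)\big).
$$
It is $\mathcal O_{\widetilde Z}$-linear because $\nu$ is birational and the target is torsion-free. Such a map is a differential operator. ∎

**Part (1)** now follows from Lemma 5.2 and Theorem B applied to $\widetilde Z$.

For parts (2) and (3), we also use symbols, as in [M1]. On a smooth variety, a nonzero operator $\mathcal O(aH)\to\mathcal O(bH)$ of exact order $m$ has a nonzero symbol
$$
\operatorname{Sym}^m\Omega_Z\to\mathcal O((b-a)H). \tag{5.1}
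$$

### K3 surfaces

By part (1), we may assume that $Z$ is uniruled. By Shioda [Sh], a smooth projective surface dominated by a ruled surface has Picard number equal to its second Betti number. So $Z$ has Picard number 22.

By Rudakov and Shafarevich, such a K3 surface has a genus one fibration with *smooth* general fibre $C$, in every characteristic; see [Li, Definition 7.6 and Theorem 7.7(1)].

The bundle $\Omega_Z|_C$ is an extension of $\mathcal O_C$ by $\mathcal O_C$. Hence $\operatorname{Sym}^m\Omega_Z|_C$ is an iterated extension of copies of $\mathcal O_C$. Restricting (5.1) to a general fibre gives $a\le b$, and Lemma 5.2 proves part (2).

### Complete intersections

Let $Z\subset\mathbb P^N$ have dimension $n$ and multidegree $(d_i)$, with $\omega_Z=\mathcal O(r)$ and $r\ge0$. Let $H$ be the hyperplane class. The case $n=2$, $r=0$ is covered by part (2).

In the other cases we show that $L_{\min}(\Omega_Z)\ge0$. Then (5.1) forces $a\le b$, and Lemma 5.2 applies. The inequality is clear for $n=1$. Suppose that it fails.

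**Case $n\ge3$** (due to Noma [No]). By the Grothendieck–Lefschetz theorem, $\operatorname{Pic}Z=\mathbb ZH$. Some $F^{e*}\Omega_Z$ has a subsheaf of positive degree and rank $0<j<n$. Hence $H^0\big((F^{e*}\Omega_Z^j)(-u)\big)\ne0$ for some $u>0$.

Now $\Omega_Z$ is a subbundle of
$$
\widetilde\Omega=\operatorname{coker}\Big(\bigoplus_i\mathcal O(-d_i)\to\mathcal O(-1)^{N+1}\Big).
$$
The Koszul complex resolves $\bigwedge^j\widetilde\Omega$, in length $j$, by sums of line bundles $\mathcal O(v)$ with $v<0$. The same holds after applying $F^{e*}$ and twisting by $\mathcal O(-u)$. Since $H^i(\mathcal O(v))=0$ for $i<n$ and $v<0$, the resolved bundle has no sections. This is a contradiction.

**Case $n=2$, $r\geq1$.** The strong slopes of $\Omega_Z$ satisfy $b_1>0>b_2$. If the strong filtration were not defined on $Z$, Lemma 3.1 and (2.1) would give $p(b_1-b_2)\le b_1$, which is impossible. So there is an exact sequence on $Z$
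$$
0\to\mathcal O(K_Z-B)\to\Omega_Z\to I_\Gamma(B)\to0,
$$
where $\Gamma$ is a finite subscheme and $B\cdot H<0$.

The bundle $\Omega_Z(2)$ is globally generated, hence so is $I_\Gamma(B+2H)$. Intersecting the zero loci of two general sections gives $\operatorname{length}\Gamma\le(B+2H)^2$. Therefore
$$
c_2(Z)=(K_Z-B)\cdot B+\operatorname{length}\Gamma\le(r+4)\,B\cdot H+4H^2<4H^2 .
$$
On the other hand, $\sum(d_i-1)=r+3$ and $d_i^2-1\ge3(d_i-1)$. The Euler and normal sequences then give
$$
2c_2(Z)=\Big(r^2-3+\sum_i(d_i^2-1)\Big)H^2\ge(r^2+3r+6)H^2\ge10H^2 .
$$
This contradiction proves part (3).

## 6. Proof of Theorem A, part (4)

This section has its own notation. Let $X$ be a smooth del Pezzo surface of degree 4. It is the blow-up of $\mathbb P^1\times\mathbb P^1$ at four points
$$
P_1=(0,0),\quad P_2=(1,1),\quad P_3=(\infty,\infty),\quad P_4=(\lambda_1,\lambda_2),
$$
where $\lambda_1,\lambda_2\in k\setminus\{0,1\}$ are distinct. Let $E_i$ be the exceptional curves, and let $D$ be the pullback of the class $(1,1)$.

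The surface has ten conic bundles $\pi:X\to\mathbb P^1$, with fibre classes
$$
(1,0),\quad(0,1),\quad D-E_i-E_j\ \ (i<j),\quad C_1=(2,1)-\sum E_i,\quad C_2=(1,2)-\sum E_i .
$$
Call the last two $\pi_1$ and $\pi_2$. If $\pi$ has fibre class $C$, then $R\pi_*M=0$ if and only if $R\Gamma(M)=R\Gamma(M(C))=0$.

Let $\mathcal T_0$ be the category of coherent sheaves $M$ with $R\pi_*M=0$ for the first eight conic bundles. Let $\mathcal T\subset\mathcal T_0$ be defined by all ten. Both categories are closed under summands and $F_*$, and $\mathcal T$ is preserved by $\operatorname{Aut}X$.

### 6.1. Sheaves as linear operators

Let $e_1,e_2$ be the standard basis of $k^2$. Put $\ell_t=\langle e_1+te_2\rangle$ and $\ell_\infty=\langle e_2\rangle$. Given an endomorphism $\theta$ of a finite-dimensional vector space $U$, set $V=U\otimes k^2$ and
$$
V_1=U\otimes\ell_0,\quad V_2=U\otimes\ell_1,\quad V_3=U\otimes\ell_\infty,\quad V_4=\{u\otimes e_1+\theta u\otimes e_2: u\in U\}.
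$$
Define the vector bundle
$$
S(\theta)=V\otimes\mathcal O(-D)+\sum_iV_i\otimes\mathcal O(E_i-D)\ \subset\ V\otimes\mathcal O\Big(\sum_iE_i-D\Big). \tag{6.1}
$$
For a scalar $t$ acting on $U=k$, the bundle $S(t)$ has rank two.

**Lemma 6.1.** *The functor $S$ is an exact equivalence from the category of endomorphisms having neither $0$ nor $1$ as an eigenvalue onto $\mathcal T_0$. For such $\theta$, we have $R\pi_{i*}S(\theta)=0$ if and only if $\lambda_i$ is not an eigenvalue of $\theta$.*

*Proof.* Let $\mathcal A\subset D^b(X)$ be defined by
$$
R\Gamma(M)=R\Gamma(M(1,0))=R\Gamma(M(0,1))=0.
$$
By Orlov's blow-up formula [Or], $\mathcal A$ is generated by $\mathcal O(-D)$ and the $\mathcal O_{E_i}(-1)$. Hence it is generated by $\mathcal O(-D)$ and the four bundles $\mathcal O(E_i-D)$. These form a strong exceptional collection. The only maps between distinct members are multiples of the inclusions $\mathcal O(-D)\to\mathcal O(E_i-D)$.

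By tilting theory [Bo], the functor
$$
M\longmapsto\big(R\Gamma(M(D-E_i))\to R\Gamma(M(D))\big)_{i=1}^4 \tag{6.2}
$$
identifies $\mathcal A$ with the derived category of representations $(V_i\to V)_{i=1}^4$ of the four-subspace quiver. The five line bundles correspond to the indecomposable projectives. The standard projective resolution then shows that a system of subspaces corresponds to the sheaf (6.1).

Consider the exact sequences
$$
0\to\mathcal O(D-E_i-E_j)\to\mathcal O(D-E_i)\oplus\mathcal O(D-E_j)\to\mathcal O(D)\to0.
$$
They show that the other six conditions defining $\mathcal T_0$ say that $V_i\oplus V_j\to V$ is bijective for all $i\neq j$, in each cohomological degree. These representations are exactly the ones attached to endomorphisms without the eigenvalues $0$ and $1$. Every complex of quiver representations is the sum of its shifted cohomology objects, so the first claim follows.

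The tautological subbundle $\mathcal O(-1,0)\subset k^2\otimes\mathcal O$ equals $\ell_0,\ell_1,\ell_\infty,\ell_{\lambda_1}$ along $E_1,\dots,E_4$. Twisting it by $\sum E_i-D$ gives a subbundle of $S(\lambda_1)$ and an exact sequence
$$
0\to\mathcal O(-C_1)\to S(\lambda_1)\to\mathcal O(0,-1)\to0 .
$$
Thus $R\Gamma(S(\theta)(C_1))=R\operatorname{Hom}(S(\lambda_1),S(\theta))$. Computed on the quiver, this complex lies in degrees 0 and 1 and has Euler characteristic $(4+4-8)\dim U=0$. Its $H^0$ is $\ker(\theta-\lambda_1)$. This proves the claim for $\pi_1$, and the case of $\pi_2$ is symmetric. ∎

### 6.2. The action of Frobenius

Let $\Phi:X\to X'$ be the $k$-linear Frobenius. The surface $X'$ has parameters $\lambda_1^p,\lambda_2^p$. Write $S'$ for the corresponding functor on $X'$.

**Lemma 6.2.** *There are $p^2\times p^2$ matrices $\alpha,\beta$, with $\operatorname{rk}\beta=p$, such that*
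$$
\Phi_*S(\theta)\cong S'(1\otimes\alpha+\theta\otimes\beta)\qquad\text{for } S(\theta)\in\mathcal T_0 .
$$
*For $c\in\{0,1\}$ and $t\in k$, the kernel of $\alpha+t\beta-c$ has dimension $p$ if $t=c$, and is zero otherwise.*

*Proof.* Let $A$ be the space of forms of bidegree $(p-1,p-1)$. Let $A_i^m\subset A$ consist of the forms of multiplicity at least $m$ at $P_i$. By the projection formula and (6.1), the functor (6.2) sends $\Phi_*S(\theta)$ to $V\otimes A$ with the subspaces
$$
H^0\big(S(\theta)(pD-pE_i)\big)=V\otimes A_i^p+V_i\otimes A_i^{p-1}. \tag{6.3}
$$

For $i\ne j$, choose coordinates with $P_i=(0,0)$ and $P_j=(\infty,\infty)$. The monomial $x^ay^b$ has multiplicities $a+b$ and $2p-2-a-b$ at these points. Hence
$$
A=A_i^p\oplus A_{ij}\oplus A_j^p,\qquad A_i^{p-1}=A_i^p\oplus A_{ij},
$$
where $A_{ij}=A_i^{p-1}\cap A_j^{p-1}$ has dimension $p$.

For a line $\ell\subset k^2$, put $N_i(\ell)=k^2\otimes A_i^p+\ell\otimes A_i^{p-1}$. The decomposition gives
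$$
\dim N_i(\ell)=p^2,\qquad N_i(\ell)\cap N_j(\ell')=(\ell\cap\ell')\otimes A_{ij}. \tag{6.4}
$$
So we can write $k^2\otimes A=W\oplus W$ in such a way that $N_1(\ell_0)$, $N_2(\ell_1)$ and $N_3(\ell_\infty)$ are $W\oplus0$, the diagonal and $0\oplus W$. Then $N_4(\ell_0)$ is the graph of an endomorphism $\alpha$ of $W$.

Now
$$
N_4(\ell_t)=(k^2\otimes A_4^p)\oplus\big((e_1+te_2)\otimes A_{34}\big).
$$
Define a map $N_4(\ell_0)\to N_3(\ell_\infty)$ to be zero on the first summand and $e_1\otimes a\mapsto e_2\otimes a$ on the second. Write it as $(w,\alpha w)\mapsto(0,\beta w)$. Then $\operatorname{rk}\beta=p$, and $N_4(\ell_t)$ is the graph of $\alpha+t\beta$.

In the same way, the fourth subspace in (6.3) is the graph of $1\otimes\alpha+\theta\otimes\beta$. The statement about kernels is (6.4). ∎

**Proposition 6.3.** *The polynomial $g(t,s)=\det(s-\alpha-t\beta)$ has an irreducible factor $h$ with $0<\deg_th<\deg_sh$.*

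*Proof.* Suppose not.

**Step 1: the form of $g$.** The polynomial $g$ is monic in $s$, and its total degree equals $\deg_sg$. The same holds, up to scalars, for each factor. Also $\deg_tg\le\operatorname{rk}\beta=p$. Our assumption therefore gives $g=b(s)\,g_0(t,s)$, where $g_0$ has total degree at most $p$.

By Lemma 6.2, $b(0)b(1)\ne0$, and $g$ has multiplicity at least $p$ at both $(0,0)$ and $(1,1)$. A plane curve of degree at most $p$ with two such points is $p$ times the line joining them. Hence
$$
g=b(s)(s-t)^p. \tag{6.5}
$$

**Step 2: the parameters lie in $\mathbb F_p$.** Put $t=\lambda_i^p$, and suppose $t\ne\lambda_i$. Then $R\pi_{i*}S(t)=0$, so the corresponding vanishing holds for $\Phi_*S(t)$. By Lemma 6.1 on $X'$, the scalar $\lambda_i^p$ is not an eigenvalue of $\alpha+t\beta$. This contradicts (6.5).

Thus $\lambda_1,\lambda_2\in\mathbb F_p\setminus\{0,1\}$. In particular $p$ is odd and $X'=X$.

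**Step 3: an involution.** Since $p$ is odd, $X$ is an intersection of two diagonal quadrics in $\mathbb P^4$. Changing the sign of one coordinate gives an involution $\sigma$. It fixes pointwise a smooth genus one curve $B\in|-K_X|$, and it acts by $-1$ on $\mathcal O_B(-B)$.

The Frobenius twist $\sigma'$ satisfies $\Phi\sigma=\sigma'\Phi$. Since $\Phi^*$ is multiplication by $p$ on $\operatorname{Pic}X$, the maps $\sigma$ and $\sigma'$ act identically on $\operatorname{Pic}X$. An automorphism acting trivially on $\operatorname{Pic}X$ descends to an element of $\mathrm{PGL}_2\times\mathrm{PGL}_2$ fixing the $P_i$, so it is the identity. Hence $\sigma$ commutes with $\Phi$.

It follows that $\Phi^*B=pB$, and that $\Phi$ restricts to the Frobenius endomorphism $\Phi_B$ of $B$. Its norm map $\operatorname{Nm}$ has degree $p$ on $\operatorname{Pic}^0B$.

For a $\sigma$-linearized bundle $M$, let $d(M)\in\operatorname{Pic}B$ be the determinant of the $+1$ eigenbundle of $M|_B$. This is multiplicative in equivariant exact sequences.

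For $L\in\operatorname{Pic}^2B$, consider the rank two bundle
$$
G_L=\ker\big(H^0(B,L)\otimes\mathcal O_X\to L\big),
$$
with its natural linearization. We have $R\Gamma(G_L)=0$. For a conic class $C$, the base-point-free pencil trick shows that
$$
H^0(B,L)\otimes H^0(X,\mathcal O(C))\to H^0(B,L(C))
$$
is bijective unless $L\cong\mathcal O_B(C)$. So for all but finitely many $L$, the bundle $G_L$ lies in $\mathcal T$, and hence $G_L\cong S(t)$ for some scalar $t$.

**Step 4: two computations of $d(\Phi_*G_L)$.** There is an exact sequence
$$
0\to L(-B)\to G_L|_B\to L^{-1}\to0,
$$
where $\sigma$ acts by $-1$ on the left term and by $+1$ on the right term. Thus $d(G_L)=L^{-1}$, and the opposite linearization gives $L(-B)$.

The bundle $(\Phi_*G_L)|_B$ has an equivariant filtration with quotients $\Phi_{B*}\big(G_L(-jB)|_B\big)$ for $0\le j<p$. Their invariant parts are:

* $\Phi_{B*}\big(L^{-1}(-jB)\big)$ for the $(p+1)/2$ even values of $j$;
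* $\Phi_{B*}\big(L(-(j+1)B)\big)$ for the $(p-1)/2$ odd values of $j$.

Taking determinants gives
$$
d(\Phi_*G_L)=\operatorname{Nm}(L)^{-1}\otimes J, \tag{6.6}
$$
with $J$ independent of $L$.

For the second computation, take a composition series of $\Phi_*G_L$ among linearized objects of $\mathcal T$. A simple linearized object is generated by some $S(s)$ and its $\sigma$-translate. So it is either $S(s)$ with one of at most two linearizations, or the induced object $S(s)\oplus\sigma^*S(s)$. When $S(s)\cong G_L$, the induced object splits and is not simple.

By (6.5), the only values of $s$ that occur are $t$ and the roots of $b$. Hence each composition factor is $G_L$ with one of its two linearizations, or belongs to a finite set independent of $L$. Therefore
$$
d(\Phi_*G_L)\in L^m\otimes\Xi \tag{6.7}
$$
for some integer $m$ with $|m|\le p^2$, where $\Xi\subset\operatorname{Pic}B$ is a fixed finite set.

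By (6.6) and (6.7), for some $m$ the morphism $L\mapsto\operatorname{Nm}(L)\otimes L^m$ is constant on an infinite subset of the curve $\operatorname{Pic}^2B$. It is then constant, so $\operatorname{Nm}=[-m]$ on $\operatorname{Pic}^0B$. Taking degrees gives $p=m^2$, which is absurd. ∎

### 6.3. End of the proof

Suppose that a nonzero torsion-free sheaf $E$ on $X$ has finite Frobenius type. For some $\delta>0$, an indecomposable sheaf $M$ occurs at least $\delta q^2$ times in $F^e_*E$ for infinitely many $e$.

If $C$ is zero or a conic class, the Leray spectral sequence for a conic bundle gives
$$
h^i\big((F^e_*E)(C)\big)=h^i(E(qC))=O(q).
$$
So all cohomology of $M(C)$ vanishes, and $M=S(\theta)\in\mathcal T$.

The sheaf $M$ also has finite Frobenius type. Hence a single nonzero polynomial, of degree $d$ say, annihilates the endomorphisms corresponding to all the $F^e_*M$.

Let a superscript $(e)$ denote raising coefficients to the power $p^e$. Define matrices over $k[t]$ by
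$$
T_0=(t),\qquad T_{e+1}=1\otimes\alpha^{(e)}+T_e\otimes\beta^{(e)} .
$$
Fix an eigenvalue $t_0$ of $\theta$. By Lemma 6.2, the endomorphism corresponding to the $e$-fold $k$-linear Frobenius pushforward of $M$ restricts to $T_e(t_0)$ on an invariant subspace. This pushforward differs from $F^e_*M$ only by an automorphism of $k$. So for every $e$ there is a nonzero polynomial $Q_e$ with
$$
\deg Q_e=d,\qquad Q_e(T_e(t_0))=0. \tag{6.8}
$$

Take $h$ from Proposition 6.3, and put $u=\deg_th$ and $v=\deg_sh$, so that $0<u<v$. In $\overline{k(t)}$, set $\tau_0=t$ and successively choose $\tau_{j+1}$ with
$$
h^{(j)}(\tau_j,\tau_{j+1})=0.
$$
Each $\tau_j$ is transcendental over $k$, since $h$ is irreducible and involves both variables. By induction, $\tau_j$ is an eigenvalue of $T_j$. Indeed, on the tensor product of a $\tau_j$-eigenline with the last factor, $T_{j+1}$ acts as $\alpha^{(j)}+\tau_j\beta^{(j)}$.

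Regard $\tau_0,\dots,\tau_e$ as functions on the smooth projective curve with function field $k(\tau_0,\dots,\tau_e)$. The field $k(\tau_j,\tau_{j+1})$ has degree $v$ over $k(\tau_j)$ and degree $u$ over $k(\tau_{j+1})$. Hence
$$
\deg\tau_e=(u/v)^e\deg t .
$$

By (6.8), the matrix $Q_e(T_e)/(t-t_0)$ has entries in $k[t]$. Its nonzero eigenvalue $Q_e(\tau_e)/(t-t_0)$ is therefore integral over $k[t]$. So the zero divisor of $Q_e(\tau_e)$ contains the zero divisor of $t-t_0$, and
$$
\deg t\le\deg Q_e(\tau_e)=d\,(u/v)^e\deg t .
$$
This is false for large $e$. The proof of Theorem A is complete. ∎

## 7. Sharpness and limits

**The operator bound is attained.** Let $N$ be a very ample line bundle on an abelian variety of dimension at least two. Let $X$ be the cyclic cover $z^p=f$, for a general $f\in H^0(N^p)$. Then $X$ is normal and not uniruled, and $\omega_X$ is the pullback of $N^{p-1}$. The operator
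$$
(\partial/\partial z)^{p-1}:\mathcal O_X\to\omega_X^{-1}
$$
attains the bound in Theorem B. In particular, Theorem A(1) cannot be proved by excluding operators of negative degree.

**Positivity of $K_X$ cannot replace non-uniruledness for normal varieties.** Let $P=k[x,y,z]$, let $f$ be a general form of degree $pm$, and let $R=P[w]/(w^p-f)$. Then $R\subset P^{1/p}\subset R^{1/q}$, and $R^{1/q}$ is free over $P^{1/p}$. So $R$ has FFRT, as observed by Shibuta [Sb]. Yet $\operatorname{Proj}R$ is normal, and its canonical divisor is ample for large $m$.

I do not settle whether a *smooth* uniruled variety with nef canonical divisor can have a section ring with FFRT. In particular, uniruled Calabi–Yau varieties of dimension at least three remain open outside the cases covered by Theorem A.
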